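# ON THE EXCEPTIONAL MASSES IN THE STABILITY PROBLEM FOR THE KLEIN–GORDON EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve $u_{tt}-\Delta u+m^2u=f(x,u)$ on the sphere $S^d$, with data of size $\varepsilon$ in $H^s\times H^{s-1}$. Bambusi, Delort, Grébert and Szeftel proved that, for any $r$ and all large $s$,
$$\|u(t)\|_s\ll\varepsilon\qquad(|t|\ll\varepsilon^{-r}),$$
provided that $m$ avoids a set of measure zero. They asked what happens on this set. We show that the estimate is false, in every dimension, whenever $m^2$ is rational and $m\ne(d-1)/2$. For one fixed nonlinearity $a(x)u^p$, every norm with $s>1$ can grow by an arbitrarily large factor in time $O(\varepsilon^{1-p})$. On the circle the same holds for a pure power $u^p$ at a dense set of masses.

## 1. Introduction and statement of results

For $d\ge1$ and $m>0$ consider real solutions of
$$u_{tt}-\Delta u+m^2u=f(x,u)\qquad(x\in S^d),\tag{1.1}$$
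where $f$ is smooth and vanishes to order at least two at $u=0$. Put $\Lambda=(m^2-\Delta)^{1/2}$, let $\|\cdot\|$ be the norm of $L^2(S^d)$, and write
$$\|u(t)\|_s^2=\|\Lambda^su(t)\|^2+\|\Lambda^{s-1}u_t(t)\|^2.\tag{1.2}$$
If $f=O(u^p)$ and $s>d/2$, the local theory shows that a solution of size $\varepsilon$ keeps this size for a time $c\varepsilon^{1-p}$.

For most masses much more is true. After work of J. Bourgain [4] and D. Bambusi [1] in one dimension, the following was proved by Bambusi, Delort, Grébert and Szeftel [3, Theorem 2.1]. For each $r$ there is a null set $\mathcal N_r\subset(0,\infty)$ such that, if $m\notin\mathcal N_r$ and $s\ge s_0(m,r)$, then for every $f$ there are $c,C,\varepsilon_0>0$ with
$$\|u(0)\|_s\le\varepsilon<\varepsilon_0\quad\Longrightarrow\quad\|u(t)\|_s\le C\varepsilon\qquad(|t|\le c\varepsilon^{-r}).\tag{1.3}$$
Almost global existence on a general compact manifold, again for almost all $m$, was obtained recently in [2]. The introduction of [3] raises the question of what happens when $m$ is exceptional.

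Masses with a resonance are easy to find. This does not disprove (1.3), because $C$ may be as large as we please. Bourgain [5] produced growing solutions of a one-dimensional wave equation, but with a spectrally modified Laplacian. F. Giuliani [10] obtained any prescribed finite growth on the circle, with a potential and a nonlinearity that depend on the growth prescribed. Growth of Sobolev norms is also known for Schrödinger equations [7], [8], [14], for the half-wave equation [6], [9], and for waves on Schwarzschild–AdS spacetimes [13]. None of these works gives a mass for which (1.3) fails.

Our purpose is to show that it fails for all rational values of $m^2$, with at most one exception in each dimension.

**THEOREM 1.** *Let $d\ge1$, $m>0$, $m^2\in\mathbb Q$ and $m\ne(d-1)/2$. There are an integer $p\ge4$ and a real function $a\in C^\infty(S^d)$ with the following property. For each $L\in\mathbb N$ there are $T>0$ and a non-zero pair $(u_0,u_1)$ of finite sums of spherical harmonics such that, for all sufficiently small $\varepsilon>0$, the solution of*
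$$u_{tt}-\Delta u+m^2u=a(x)u^p,\qquad(u,u_t)|_{t=0}=\varepsilon(u_0,u_1)\tag{1.4}$$
*exists and is smooth for $0\le t\le T\varepsilon^{1-p}$, and*
$$\|u(T\varepsilon^{1-p})\|_s\ge2^{L(s-1)-1}\|u(0)\|_s\qquad(s\ge1).\tag{1.5}$$

The equation does not depend on $L$, $s$ or $\varepsilon$. By the local theory, the exponent $1-p$ of $\varepsilon$ is best possible. For example, when $d=m=1$ the proof gives $p=7$, and uses Fourier modes from the sequence $1,7,41,239,\dots$.

For certain masses on the circle no variable coefficient is needed, and a single explicit initial profile suffices.

**THEOREM 2.** *Let $p\ge4$ be even, $q=p-1$, $\sigma=(-1)^{p/2}$, $n\in\mathbb N$ and $m^2=4n^2/(q^2-4)$. Let $u$ be the $2\pi$-periodic solution of*
$$u_{tt}-u_{xx}+m^2u=u^p,\qquad u(0)=2\sigma\varepsilon\sin nx,\qquad u_t(0)=-\sigma\varepsilon m(2+q\cos nx).$$
*Then for every $s>1$*
$$\lim_{\tau\to\infty}\ \liminf_{\varepsilon\to0+}\ \varepsilon^{-1}\|u(\tau\varepsilon^{-q})\|_s=\infty.\tag{1.6}$$

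Taking first $L$ large and then $\varepsilon$ small in (1.5), we obtain

**Corollary 1.** *For the equation in Theorem 1, the assertion (1.3) is false for all $s>1$ and $r\ge p$, whatever the constants. Hence, on every sphere and for any permissible choice of the sets $\mathcal N_r$, their union is dense in $(0,\infty)$.*

The numbers $2n(q^2-4)^{-1/2}$ with $q$ odd are dense in $(0,\infty)$, so Theorem 2 gives

**Corollary 2.** *On the circle there is a dense set of masses, for each of which (1.3) fails with some $f=u^p$, for all $s>1$ and $r\ge p$.*

We do not treat irrational $m^2$, or the completely resonant mass $m=(d-1)/2$. Our results concern the bound (1.3), and we do not assert that the solutions blow up.

Section 2 contains the arithmetic lemmas, which supply arbitrarily long chains of resonances of one fixed order. In Section 3 we show that energy runs to the ends of such a chain. Theorems 1 and 2 are proved in Sections 4 and 5.

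**Remarks.** The general scheme of solving a resonant system and then approximating the full equation by it is that of Colliander, Keel, Staffilani, Takaoka and Tao [8]. Even powers and $x$-dependent coefficients were used by Giuliani [10] to make a resonant Hamiltonian degenerate. The use of positivity to drive a cascade is familiar from dyadic models of the Euler equations (see [12]). The spacing inequality (2.5) below is the elementary one used by Ivić and Sargos [11, proof of Lemma 2].

## 2. Lemmas on the spacing of the frequencies

Put $\rho=(d-1)/2$ and $\mu=m^2-\rho^2$. Under the hypotheses of Theorem 1, $\mu$ is a non-zero rational number. On spherical harmonics of degree $\ell$ the operator $\Lambda$ equals $((\ell+\rho)^2+\mu)^{1/2}$. We denote the set of these frequencies by $\Sigma$, and the spectral projections by $\Pi_\omega$ $(\omega\in\Sigma)$.

Given an integer $q\ge3$, define $\lambda>2$ by
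$$\lambda+\lambda^{-1}=q.$$
We write $w^*$ for the conjugate of $w\in\mathbb Q(\lambda)$, so that $\lambda^*=\lambda^{-1}\in\mathbb Z[\lambda]$.

**LEMMA 1.** *If $\mu\in\mathbb Q\setminus\{0\}$, there is an integer $q\ge3$ for which arbitrarily large $N\in\mathbb Q(\lambda)$ satisfy*
$$NN^*=-\mu/4,\qquad N\lambda^j+N^*\lambda^{-j}\in\rho+\mathbb Z\quad(j\in\mathbb Z).\tag{2.1}$$

**Proof.** Let $D$ be the denominator of $\mu$, and let $n\in\rho+\mathbb Z$ be large. The integer $4D^2(n^2+\mu)$ differs from the square $(2Dn)^2$ by a fixed non-zero amount. Hence $\theta=(n^2+\mu)^{1/2}$ is irrational. Write $\theta^2=A/B$ with $A,B\in\mathbb N$, and choose $X,Y\in\mathbb N$ with $X^2-4ABY^2=1$. Then $X$ is odd and $X\ge3$. Take
$$q=2X,\qquad\lambda=X+2BY\theta.$$
The traces $t_j$ of $\frac12(n+\theta)\lambda^j$ satisfy
$$t_0=n,\qquad t_1=nX+2AY,\qquad t_{j+1}+t_{j-1}=2Xt_j.$$
Since $2\rho\in\mathbb Z$, they all lie in $\rho+\mathbb Z$. Thus $N=\frac12(n+\theta)\lambda^J$ satisfies (2.1) for every $J\in\mathbb N$. ∎

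For $P\in\mathbb Z[X,X^{-1}]$, let $|P|$ be the sum of the absolute values of the coefficients.

**LEMMA 2.** *Let $q\ge3$.*

a) *If $w\in\mathbb Z[\lambda]$, $w>0$ and $ww^*=1$, then $w=\lambda^h$ for some $h\in\mathbb Z$.*

b) *If $P\ne0$ and $P(\lambda)=0$, then $|P|\ge q+2$. Equality holds only for $P=\pm X^j(q-X-X^{-1})$.*

c) *If $|P|\le q+1$ and $P(\lambda)=\lambda^h$, then either $P=X^h$ or*
$$P=qX^j-X^{2j-h}\quad(j=h\pm1),\qquad\text{or}\qquad P=X^{j-1}+X^{j+1}-(q-1)X^j\quad(j=h).\tag{2.2}$$

**Proof.** In a) we may suppose that $1\le w<\lambda$. The number $w-w^{-1}=w-w^*$ is an integral multiple of $\lambda-\lambda^{-1}$, and it lies in $[0,\lambda-\lambda^{-1})$. Hence $w=1$.

In b) we have $P=(q-X-X^{-1})G$ with $G\in\mathbb Z[X,X^{-1}]$. Let $g$ and $g'$ be the lowest and highest non-zero coefficients of $G$. The two extreme coefficients of $P$ contribute $|g|+|g'|$ to $|P|$. By the triangle inequality the others contribute at least $q|G|-(2|G|-|g|-|g'|)$. Therefore
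$$|P|\ge(q-2)|G|+2|g|+2|g'|\ge q+2,$$
and equality requires $|G|=1$. Part c) follows on applying b) to $P-X^h$. ∎

Let now $q$ and $N$ be as in Lemma 1. For $w\in\mathbb Z[\lambda]$ set
$$n(w)=Nw+N^*w^*,\qquad\Omega(w)=Nw-N^*w^*.$$
Then $N^*\ll N^{-1}$, and
$$2n(w)\in\mathbb Z,\qquad\Omega(w)^2=n(w)^2+\mu ww^*.\tag{2.3}$$
For fixed $j$ and large $N$, the number $\ell_j=n(\lambda^j)-\rho$ is a positive integer, and $\omega_j=\Omega(\lambda^j)$ is the frequency of the harmonics of degree $\ell_j$. We have
$$\ell_j\sim\omega_j\sim N\lambda^j\quad(N\to\infty),\qquad\omega_{j-1}+\omega_{j+1}=q\omega_j.\tag{2.4}$$

**LEMMA 3.** *Let $\mathcal W$ be a finite subset of $\mathbb Z[\lambda]\setminus\{0\}$. There is $c_0\in(0,\frac12)$ such that the following holds for all large $N$ and all $w\in\mathcal W$.*

a) *If $\Omega(w)\in\Sigma$, then $w=\lambda^h$ for some $h\in\mathbb Z$.*

b) *If $\omega,\omega'\in\Sigma$ and $\omega\le c_0N$, then $\Omega(w)\ne\omega\pm\omega'$.*

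**Proof.** In a), (2.3) gives $n'^2-n(w)^2=\mu(ww^*-1)$ for some $n'\in\frac12\mathbb Z$. The right-hand side is bounded, while $|n(w)|\to\infty$. Thus both sides vanish for large $N$, and $ww^*=1$. Also $w>0$, since $\Omega(w)\sim Nw$, and Lemma 2 a) applies.

Suppose that equality holds in b). If $c_0\le\frac14\min_{\mathcal W}|w|$, then $\omega'\gg N$. Hence $2\omega'$ and $2\Omega(w)$ are both within $O(1/N)$ of an integer, and so
$$\operatorname{dist}(2\omega,\mathbb Z)\ll1/N,$$
with a constant independent of $c_0$.

Assume first that $2\omega\notin\mathbb Z$, and let $k$ be the nearest integer. Then $|4\omega^2-k^2|\ge1/D$, where $D$ is the denominator of $\mu$. Since $\omega\ge m$, this gives
$$\operatorname{dist}(2\omega,\mathbb Z)\gg1/\omega\ge1/(c_0N),\tag{2.5}$$
which is a contradiction when $c_0$ is small.

If $2\omega\in\mathbb Z$, note that $\Omega(w)$ is non-zero and equal to minus its conjugate. It is therefore irrational, with a rational square. Then $\omega'^2=(\Omega(w)-\omega)^2$ is irrational, which is again impossible. ∎

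## 3. Lemmas on the resonant system

The relations (2.4) will lead to the system
$$M_j\alpha_j'=g_{j-1}\alpha_{j-1}^q\alpha_{j-2}+g_{j+1}\alpha_{j+1}^q\alpha_{j+2}-qg_j\alpha_j^{q-1}\alpha_{j-1}\alpha_{j+1}\tag{3.1}$$
for real functions $\alpha_j(\tau)$. Here $q\ge3$, $M_j>0$ and $g_j\ge0$, and terms with a zero coefficient are omitted. With
$$I_j=\tfrac12M_j\alpha_j^2,\qquad\Phi_j=g_j\alpha_j^q\alpha_{j-1}\alpha_{j+1}$$
we obtain
$$I_j'=\Phi_{j-1}+\Phi_{j+1}-q\Phi_j.\tag{3.2}$$

**LEMMA 4.** *Let $(\alpha_j)$ be a bounded solution of (3.1) on $[0,\infty)$. Suppose that all its components are positive for $\tau>0$, and that each $\Phi_j$ is integrable. Then $\alpha_j(\tau)\to0$ as $\tau\to\infty$, for every $j$ with $g_j>0$.*

**Proof.** By (3.2) each $\alpha_j$ has a limit. Suppose that $g_j>0$ and $\lim\alpha_j>0$. Since $q-1\ge2$, there are $c,C>0$ such that, for large $\tau$,
$$\alpha_{j+1}'\ge c\alpha_{j-1}-C\alpha_{j+1}^2,\qquad\alpha_{j-1}'\ge c\alpha_{j+1}-C\alpha_{j-1}^2.\tag{3.3}$$
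As $\Phi_j$ is integrable, one of $\alpha_{j\pm1}$ tends to zero. So does the other, for otherwise (3.3) would bound the derivative of the first from below by a positive constant. Thus the positive function $\beta=\alpha_{j-1}+\alpha_{j+1}$ tends to zero. But (3.3) then gives $\beta'\ge c\beta-C\beta^2>0$ for large $\tau$, a contradiction. ∎

**LEMMA 5.** *Consider (3.1) for $-1\le j\le L$, with $g_0,\dots,g_{L-1}>0$ and all other $g_j=0$. Let $\alpha_0(0)=1$, let $\alpha_{-1}(0)>0$ be determined by $I_{-1}(0)=I_0(0)$, and let $\alpha_j(0)=0$ for $j\ge1$. The solution is global, and there is $\tau_*>0$ with*
$$\lambda^LI_L(\tau_*)>\tfrac12\sum_j\lambda^jI_j(0).\tag{3.4}$$

**Proof.** By (3.2) both sums $\sum\lambda^{\pm j}I_j$ are constant. Hence the solution is global and bounded. The only negative term in (3.1) contains the factor $\alpha_j$, so all components stay non-negative, and
$$M_j\alpha_j'\ge g_{j-1}\alpha_{j-1}^q\alpha_{j-2}-C\alpha_j.$$
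Thus $\alpha_{-1}$ and $\alpha_0$ stay positive. By induction on $j$, every $\alpha_j$ is positive for $\tau>0$. Moreover
$$\Big(\sum_jI_j\Big)'=-(q-2)\sum_j\Phi_j,\tag{3.5}$$
so the $\Phi_j$ are integrable. Lemma 4 now shows that $I_j\to0$ for $0\le j<L$.

The conserved sum $\sum(\lambda^{j+1}-\lambda^{-j-1})I_j$ does not involve $I_{-1}$. It follows that
$$\lambda^LI_L(\infty)>(1-\lambda^{-2})I_0(0)=(1-\lambda^{-1})\sum_j\lambda^jI_j(0).$$
This yields (3.4), since $\lambda>2$. ∎

## 4. Proof of Theorem 1

Take $q$ from Lemma 1, and put $p=q+1$. We write the points of $S^d$ as $(\zeta,y)\in\mathbb C\times\mathbb R^{d-1}$, where
$$\zeta=(1-|y|^2)^{1/2}e^{i\varphi}.$$
The surface measure is $d\varphi\,dy$. When $d=1$ the variable $y$ is absent. A smooth real function will be called *admissible* if it vanishes near the great circle $y=0$ (for $d\ge2$), or if it is a trigonometric polynomial of mean zero (for $d=1$).

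**LEMMA 6.** *Let $a_0$ be admissible, $L,S\in\mathbb N$ and $\gamma>0$. There are an admissible $a_1$ with $\|a_1\|_{C^S}\le\gamma$, numbers $\eta,T>0$, and data $(u_0,u_1)$, such that the conclusion of Theorem 1 holds with this $L$ for every smooth real $a$ satisfying*
$$\|a-a_0-a_1\|_{C^{2d}}\le\eta.$$

The theorem follows from this by induction. Suppose that $a^{(1)},\dots,a^{(L-1)}$ and $\eta_1,\dots,\eta_{L-1}$ have been chosen. Apply Lemma 6 with
$$a_0=\sum_{k<L}a^{(k)},\qquad S=L+2d,\qquad\gamma=2^{-L}\min(1,\eta_1,\dots,\eta_{L-1}),$$
and call the resulting function and tolerance $a^{(L)}$ and $\eta_L$. The series $a=\sum a^{(L)}$ converges in $C^\infty$. Its tail after the $L$-th term has $C^{2d}$ norm at most $\eta_L$. Hence this single function $a$ serves for every $L$.

**Proof of Lemma 6.** The substitution $v=(2\varepsilon)^{-1}e^{it\Lambda}(u+i\Lambda^{-1}u_t)$ turns (1.4) into
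$$v(t)=v(0)+\mathcal I\big[a\,(2\operatorname{Re}e^{-it\Lambda}v)^p\big](t),\qquad\mathcal I[F](t)=\frac{i\varepsilon^q}2\int_0^t\Lambda^{-1}e^{it'\Lambda}F(t')\,dt',\tag{4.1}$$
and $\|u\|_s=2\varepsilon\|\Lambda^sv\|$. Since $H^{2d}$ is an algebra, a solution with smooth data exists and remains smooth as long as its $H^{2d}$ norm is bounded.

We shall take $N$ large, as in Lemma 1, and afterwards $\varepsilon$ small. Implied constants may depend on $d,m,L,S,a_0$, and they depend on $N$ only where this is indicated. Errors are measured in the norm
$$\|F\|_*=\|(1+N^{-2}\Lambda^2)^dF\|\asymp\sum_{k=0}^{2d}N^{-k}\|F\|_{H^k}.$$
It is preserved by $e^{it\Lambda}$ and by complex conjugation, and
$$\|FG\|_*\ll N^{4d}\|F\|_*\|G\|_*,\qquad\|VF\|_*\ll\|F\|_*\max_{k\le2d}N^{-k}\|V\|_{C^k}.\tag{4.2}$$
Set $\delta=N^{-S-1}$ and $B=S+4d+3$.

a) *The coefficient and the approximate solution.* For $-1\le j\le L$ let
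$$e_j=|\zeta|^{\ell_j}e^{i(-1)^j\ell_j\varphi}.$$
This is $\zeta^{\ell_j}$ or $\bar\zeta^{\,\ell_j}$, so it is a spherical harmonic of degree $\ell_j$. Fix a smooth function $\chi\ge0$ on $\mathbb R^{d-1}$, not identically zero and supported in $1<|Y|<2$. For $d=1$ take $\chi=1$. Define
$$a_1=2\delta\,\chi(\sqrt Ny)\sum_{k=0}^{L-1}\cos\kappa_k\varphi,\qquad\kappa_k=q\ell_k+\ell_{k-1}+\ell_{k+1}\sim2qN\lambda^k.$$
Then $a_1$ is admissible, and $\|a_1\|_{C^k}\ll_k\delta N^k$. In particular $\|a_1\|_{C^S}\le\gamma$ for large $N$.

In (3.1) we take
$$M_j=2N^{\rho-1}\omega_j\|e_j\|^2\quad(-1\le j\le L),\qquad g_j=pN^\rho\int_{S^d}\chi(\sqrt Ny)|\zeta|^{\kappa_j}\quad(0\le j<L),$$
with the other $g_j$ equal to zero. The substitution $y=Y/\sqrt N$ shows that the displayed numbers have finite positive limits as $N\to\infty$. Apply Lemma 5 to the limiting system, and let $\tau_*$ be the time which it provides. Let $(\alpha_j)$ be the solution of the $N$-dependent system with the same initial values. By continuous dependence, it is bounded on $[0,\tau_*]$ uniformly in $N$, and it satisfies (3.4) for large $N$, with a margin independent of $N$.

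Choose $\vartheta\in\mathbb C$ with $\vartheta^{q-2}=-i$, and put $z_j=\vartheta\alpha_j$. Then (3.1) becomes
$$M_jz_j'=i\big(g_{j-1}z_{j-1}^q\bar z_{j-2}+g_{j+1}z_{j+1}^q\bar z_{j+2}+qg_j\bar z_j^{\,q-1}z_{j-1}z_{j+1}\big).\tag{4.3}$$
Finally set
$$\tau=\delta\varepsilon^qt/N,\qquad T=\tau_*N/\delta,\qquad Z(\tau)=\sum_jz_j(\tau)e_j,\qquad U=2\operatorname{Re}e^{-it\Lambda}Z(\tau).$$
The data are defined by $v(0)=Z(0)$. From now on $0\le t\le T\varepsilon^{-q}$.

b) *The main term.* We claim that, in the norm $\|\cdot\|_*$,
$$\mathcal I[a_1U^p](t)=Z(\tau)-Z(0)+O(N^{-B-1})+O_N(\varepsilon^q).\tag{4.4}$$

Expand $a_1U^p$ into monomials. To each monomial attach a Laurent polynomial $P$, by adding $X^j$ for each factor $z_j$ and subtracting $X^j$ for each factor $\bar z_j$. Then $|P|\le q+1$. The monomial is a product of $p$ of the functions $z_j,\bar z_j$, multiplied by
$$\delta e^{-i\Omega(P(\lambda))t}F,\qquad F=\chi(\sqrt Ny)|\zeta|^Ee^{i\nu\varphi}.$$
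Here $0\le E\ll N$, and for some $k\in[0,L-1]$ the integer $\nu$ satisfies
$$\nu/N\longrightarrow P(-\lambda)\pm2q\lambda^k\qquad(N\to\infty).\tag{4.5}$$

Since $\Sigma$ is discrete, $\Lambda-\Omega(P(\lambda))$ has a bounded inverse on the orthogonal complement of its kernel. One integration by parts shows that the component of $F$ in this complement contributes $O_N(\varepsilon^q)$.

We use Lemma 3 with $\mathcal W$ the set of non-zero values $P(\lambda)$, where $|P|\le p$ and the exponents of $P$ lie in $[-1,L]$. It shows that the kernel is non-trivial only when $P(\lambda)=\lambda^h$. It remains to evaluate $\Pi_{\omega_h}F$ in this case. By Lemma 2 c), either $P=X^h$, or $P$ is one of the polynomials (2.2). Accordingly the limit in (4.5), multiplied by $(-1)^h$, is
$$\lambda^h\pm2q\lambda^k\qquad\text{or}\qquad\lambda^h-2q\lambda^j\pm2q\lambda^k.\tag{4.6}$$
Neither number equals $-\lambda^h$, because the unit $\lambda^h$ does not lie in $q\mathbb Z[\lambda]$. The value $\lambda^h$ occurs only in the second expression, with $k=j$ and the upper sign. We call these monomials *principal*.

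For a principal monomial we have exactly $\nu=(-1)^h\ell_h$ and $E=\kappa_j-\ell_h$. The harmonics of degree $\ell_h$ with this angular frequency are the multiples of $e_h$. Hence
$$\Pi_{\omega_h}F=\frac{e_h}{\|e_h\|^2}\int_{S^d}\chi(\sqrt Ny)|\zeta|^{\kappa_j}.$$
The two types in (2.2) occur with multinomial coefficients $p$ and $pq$ respectively. Comparison with (4.3) shows that the principal monomials contribute precisely $Z(\tau)-Z(0)$.

For every other monomial with $P(\lambda)=\lambda^h$ we have $\big||\nu|-\ell_h\big|\gg N$. If $d=1$, this gives $\Pi_{\omega_h}F=0$. If $d\ge2$, we use
$$\Delta=(1-|y|^2)^{-1}\partial_\varphi^2+D_y,$$
where $D_y$ is a second order operator in $y$ with smooth coefficients. We may write $F=e^{i\nu\varphi}\psi(\sqrt Ny)$, where $\psi$ is supported in $|Y|\le2$ and each of its derivatives is bounded uniformly in $N$. On this support $\nu^2|y|^2\ll N$. Thus $N^{-1}(\Delta+\nu^2)F$ is again a function of the same kind. Since $|\ell_h(\ell_h+d-1)-\nu^2|\gg N^2$, iteration gives, for every $A\in\mathbb N$,
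$$\|\Pi_{\omega_h}F\|_*\ll\|\Pi_{\omega_h}F\|\ll_AN^{-2A}\|(\Delta+\nu^2)^AF\|\ll_AN^{-A}.$$
These monomials contribute $O_A(T\delta N^{-1-A})=O_A(N^{-A})$. This proves (4.4).

c) *The error when $d\ge2$.* Put $\xi=v-Z$ and $W=2\operatorname{Re}e^{-it\Lambda}\xi$. We shall show that
$$\|\xi(t)\|_*\le N^{-B}\qquad(0\le t\le T\varepsilon^{-q}).\tag{4.7}$$
As $\xi(0)=0$, it is enough to improve (4.7) by a factor $\frac12$ on any initial interval on which it holds. Take $\eta=N^{-2B}$, and write
$$a(U+W)^p=a_1U^p+pa_1U^qW+\mathcal R.$$

We have $\|U\|_{C^k}\ll_kN^k$. On the support of $a_0$ the quantity $|\zeta|$ is bounded away from $1$, so $a_0U$ and its derivatives are exponentially small in $N$. Every term of $\mathcal R$ contains $W^2$, or $a_0U$, or $a-a_0-a_1$. Therefore (4.2) gives $\|\mathcal R\|_*\ll N^{4d-2B}$, and
$$\|\mathcal I[\mathcal R]\|_*\ll TN^{4d-2B}\ll N^{-B-1}.\tag{4.8}$$

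We split the linear term $\mathcal I[pa_1U^qW]$ at the frequency $c_0N$ of Lemma 3. Above this frequency $\Lambda^{-1}$ has norm $O(1/N)$. By (4.2), this part is
$$\ll\delta\varepsilon^qN^{-1}\int_0^t\|\xi(t')\|_*\,dt'.\tag{4.9}$$

Now let $\omega\in\Sigma$ and $\omega\le c_0N$. Write $pa_1U^q$ as a finite sum $\sum_wV_w(\tau)e^{-i\Omega(w)t}$, with $w\in\mathcal W\cup\{0\}$. The $\omega$-component of the linear term is the sum of the expressions
$$\frac{i\varepsilon^q}{2\omega}\int_0^t\Pi_\omega\Big(V_w\,e^{it'(\omega-\Omega(w)\mp\Lambda)}\xi^\pm(t')\Big)dt',\qquad\xi^+=\xi,\quad\xi^-=\bar\xi.\tag{4.10}$$
If $w\ne0$, the operator $\omega-\Omega(w)\mp\Lambda$ is invertible by Lemma 3 b). If $w=0$, it has a kernel only for the upper sign, namely the range of $\Pi_\omega$.

This kernel contributes nothing. Indeed, by Lemma 2 b) every monomial in $V_0$ has $P=0$, so its angular frequency is $\pm\kappa_k$ for some $k$. The angular frequencies in the range of $\Pi_\omega$ have modulus at most $\omega$, and $2\omega<\kappa_k$. Hence $\Pi_\omega V_0\Pi_\omega=0$.

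We may therefore integrate by parts in (4.10) in all cases. Both $\partial_tV_w$ and, by (4.1), $\partial_t\xi$ are $O_N(\varepsilon^q)$. So each of the finitely many expressions (4.10) is $O_N(\varepsilon^q)$. Together with (4.4), (4.8) and (4.9), this gives
$$\|\xi(t)\|_*\ll N^{-B-1}+O_N(\varepsilon^q)+\delta\varepsilon^qN^{-1}\int_0^t\|\xi(t')\|_*\,dt'.$$
Since $\delta T/N=\tau_*$, Gronwall's inequality yields $\|\xi(t)\|_*\ll N^{-B-1}+O_N(\varepsilon^q)$. This is less than $\frac12N^{-B}$ when $N$ is large and $\varepsilon$ is small, and (4.7) follows.

d) *The error when $d=1$.* Here (4.4) holds without the term $O(N^{-B-1})$. We treat $a_0U^p$ in the same way, with $\pm\kappa_k$ replaced by a fixed integer $k'\ne0$.

If $P=X^h$, then $\nu=(-1)^h\ell_h+k'$. If $P$ is as in (2.2), then $|\nu|/N\to2q\lambda^j-\lambda^h>\lambda^h$. In both cases $\nu\ne\pm\ell_h$ for large $N$, and so $\mathcal I[a_0U^p]=O_N(\varepsilon^q)$. As long as $\xi=v-Z$ satisfies $\|\xi\|_*\le1$, we conclude that
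$$\|\xi(t)\|_*\ll_N\varepsilon^q+\eta+\varepsilon^q\int_0^t\|\xi(t')\|_*\,dt'.$$
Gronwall's inequality gives (4.7) once more, if $\eta$ and $\varepsilon$ are sufficiently small in terms of $N$.

e) *The growth of the norms.* We have
$$\|\Lambda\Pi_{\omega_j}Z\|^2=N^{1-\rho}\omega_jI_j.$$
By (2.4) and (3.4), for large $N$,
$$\|\Lambda\Pi_{\omega_L}Z(\tau_*)\|^2\ge\tfrac12\|\Lambda Z(0)\|^2\asymp N^{2-\rho}.$$
By (4.7), $\|\Lambda\xi\|\ll N^{1-B}$, which is of smaller order than $\|\Lambda Z(0)\|$. Hence
$$\|\Lambda\Pi_{\omega_L}v(T\varepsilon^{-q})\|\ge\tfrac12\|\Lambda v(0)\|.$$
The function $v(0)$ contains only the frequencies $\omega_{-1}$ and $\omega_0$. Therefore, for all $s\ge1$,
$$\|\Lambda^sv(T\varepsilon^{-q})\|\ge\tfrac12\,\omega_L^{s-1}\|\Lambda v(0)\|\ge\tfrac12(\omega_L/\omega_0)^{s-1}\|\Lambda^sv(0)\|.$$
Since $\omega_L/\omega_0\to\lambda^L>2^L$, we obtain (1.5). This proves Lemma 6, and with it Theorem 1. ∎

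## 5. Proof of Theorem 2

Here $q=p-1$ is odd, and the chain will be infinite in both directions. For $w\in\mathbb Z[\lambda]$ we now put
$$n(w)=\tfrac12m(w-w^*),\qquad\Omega(w)=\tfrac12m(w+w^*).$$
Since $\frac12m(\lambda-\lambda^{-1})=n$, each $n(w)$ is an integer. Moreover $\Omega(w)^2=n(w)^2+m^2ww^*$. By Lemma 2 a),
$$\Omega(w)=(n(w)^2+m^2)^{1/2}\quad\Longleftrightarrow\quad w=\lambda^h\ \text{ for some }h\in\mathbb Z.\tag{5.1}$$
Let $n_j=n(\lambda^j)$ and $\omega_j=\Omega(\lambda^j)$. The integers $n_j$ are distinct, and $n_0=0$, $n_1=n$, $\omega_0=m$, $\omega_1=mq/2$.

Consider (3.1) for $j\in\mathbb Z$, with $M_j=2\omega_j$ and $g_j=p$. Take $\alpha_0(0)=\alpha_1(0)=1$, and all other initial values zero. In the Banach space with norm $\sum\omega_j|\alpha_j|$ the vector field is polynomial, and its norm is
$$\ll\big(\sup_j|\alpha_j|\big)^q\sum_j\omega_j|\alpha_j|.$$
By (3.2) the sum $\sum\omega_j^2\alpha_j^2$ is constant. Hence $\sup_j|\alpha_j|$ is bounded and the solution is global.

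On a bounded set, adding a large multiple of $\alpha$ to the vector field gives a map that preserves non-negativity. So the solution stays non-negative. As in the proof of Lemma 5, now with induction in both directions, all $\alpha_j$ are positive for $\tau>0$. By (3.5) the $\Phi_j$ are integrable. Lemma 4 gives
$$\lim_{\tau\to\infty}\alpha_j(\tau)=0\qquad(j\in\mathbb Z).\tag{5.2}$$

The number $\vartheta=-i\sigma$ satisfies $\vartheta^{q-2}=-i$, so $z_j=\vartheta\alpha_j$ solves (4.3). Put
$$\tau=\varepsilon^qt,\qquad Z(\tau)=\sum_jz_j(\tau)e^{in_jx},\qquad U=2\operatorname{Re}e^{-it\Lambda}Z(\tau).$$
We use (4.1) with $a=1$. The data of the theorem correspond to $v(0)=\vartheta(1+e^{inx})=Z(0)$.

Fix $\tau_*>0$. For $0\le\tau\le\tau_*$ we have
$$U^p=\sum_{w\in\mathbb Z[\lambda]}F_w(\tau)e^{i(n(w)x-\Omega(w)t)},\qquad\sum_w|F_w(\tau)|\ll_{\tau_*}1,$$
where each $F_w$ is continuously differentiable.

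The polynomial $P$ attached to a monomial satisfies $P(1)\equiv p\equiv0\pmod2$. Thus the case $P=X^h$ of Lemma 2 c) does not occur. It follows from (2.2) and (4.3) that the terms with $w=\lambda^h$ contribute exactly $Z(\tau)-Z(0)$ to $\mathcal I[U^p]$.

By (5.1) and an integration by parts, every other term contributes $O_{w,\tau_*}(\varepsilon^q)$ in $H^1$. Its contribution is also $O(\int_0^{\tau_*}|F_w|\,d\tau)$, and these bounds are summable over $w$. By dominated convergence,
$$\mathcal I[U^p]=Z(\tau)-Z(0)+o(1)\qquad(\varepsilon\to0)$$
in $H^1$, uniformly for $\tau\le\tau_*$. Since $H^1(S^1)$ is an algebra, Gronwall's inequality in (4.1) shows that the solution exists up to time $\tau_*\varepsilon^{-q}$ for small $\varepsilon$, and that
$$v(\tau_*\varepsilon^{-q})\longrightarrow Z(\tau_*)\quad\text{in }H^1\qquad(\varepsilon\to0).$$
Fatou's lemma now gives
$$\liminf_{\varepsilon\to0+}\varepsilon^{-2}\|u(\tau_*\varepsilon^{-q})\|_s^2\ge8\pi\sum_j\omega_j^{2s}\alpha_j(\tau_*)^2.\tag{5.3}$$

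The sum $\sum\omega_j^2\alpha_j^2$ is a positive constant, while by (5.2) any finite set of its terms tends to zero. Since $\omega_j\to\infty$ as $|j|\to\infty$, the right-hand side of (5.3) tends to infinity with $\tau_*$ whenever $s>1$. This is (1.6). ∎
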